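\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\title{\sc\Large Successors of $E_0$ and the action of $SL_2(\mathbb Z)$ on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator*{\Av}{Av}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\ET}{E_{\mathbb T}}

\newcommand{\heading}[1]{\stepcounter{section}\bigskip
\begin{center}{\sc \Roman{section}. #1}\end{center}\nopagebreak}

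\begin{document}
\maketitle

\begin{abstract}
We prove that the orbit equivalence relation of $SL_2(\Z)$ on the
$2$-torus is hyperfinite with respect to every measure singular to
Lebesgue measure. It is therefore an immediate successor of $E_0$ under
measure reducibility, which solves a problem of Conley and Miller. Free
actions of $\F_n$ give continuum many such successors. The proof rests
on a general theorem: every non-atomic singular measure on $\R^d$,
$d\geq2$, carries a field of probability measures on the Grassmannian
which is natural under $C^1$ diffeomorphisms.
\end{abstract}

\heading{Introduction}

Let $E$ be a countable Borel equivalence relation on a standard Borel
space $X$, that is, the orbit equivalence relation of a Borel action of
a countable group. One calls $E$ \emph{hyperfinite} if it is induced by
a Borel action of $\Z$. If $\nu$ is a Borel probability measure on $X$,
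not assumed invariant, then $E$ is \emph{$\nu$-hyperfinite} if its
restriction to some $\nu$-conull Borel set is hyperfinite. If this holds
for all $\nu$, then $E$ is \emph{measure hyperfinite}. Actions of
amenable groups are measure hyperfinite \cite{cfw}, whereas a free
$\nu$-preserving action of a non-amenable group is never
$\nu$-hyperfinite (see \cite{jkl}).

Write $E\leq_B F$ if there is a Borel map $\pi$ such that
$xEy\iff\pi(x)F\pi(y)$, and let $E_0$ be eventual equality on $2^\N$. A
countable Borel equivalence relation $E$ is hyperfinite exactly when
$E\leq_B E_0$ \cite{djk}. By the Glimm--Effros dichotomy \cite{hkl},
either $E$ reduces to equality on $2^\N$, or $E_0\leq_B E$. So $E_0$
comes immediately after equality, and one would like to know whether
anything comes immediately after $E_0$.

Conley and Miller \cite{cm} studied this question for the form of
reducibility which is accessible to ergodic theory. Say that $E$ is
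\emph{measure reducible} to $F$, written $E\leq_M F$, if for every Borel
probability measure $\nu$ on $X$ there is a $\nu$-conull Borel set $C$
with $E|C\leq_B F$. Thus $E$ is measure hyperfinite if and only if
$E\leq_M E_0$. We call $E$ a \emph{measure successor of $E_0$} if
$E_0<_M E$ and no countable Borel equivalence relation $F$ satisfies
$E_0<_M F<_M E$.

\bigskip

Much of what is known just beyond hyperfiniteness comes from one
example. Let $\ET$ be the orbit equivalence relation of $SL_2(\Z)$ on
$\T^2=\R^2/\Z^2$, and let $\lambda$ be Lebesgue measure. Gaboriau and
Popa \cite{gp} used the relative property (T) of this action to
construct continuum many orbit inequivalent actions of the free groups
$\F_n$. T\"ornquist \cite{to} used it to construct $E_0$ many, and
Hjorth \cite{hj} to obtain continuum many $\leq_B$-incomparable treeable
relations. We show that nothing lies between $E_0$ and this example.

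\paragraph{Theorem 1.} $\ET$ is a measure successor of $E_0$. So is
every Borel subequivalence relation of $\ET$ which is $\lambda$-ergodic
and not $\lambda$-hyperfinite, for instance the one induced by any
non-amenable subgroup of $SL_2(\Z)$. For each $2\leq n<\infty$ there are
continuum many pairwise $\leq_M$-incomparable measure successors of
$E_0$ induced by free ergodic probability measure preserving actions of
$\F_n$.

\bigskip

The closest earlier result is the following. By a \emph{basis} we mean a
family of countable Borel equivalence relations, none measure
hyperfinite, such that every countable Borel equivalence relation which
is not measure hyperfinite lies $\leq_M$-above one of them.

\paragraph{Theorem (Conley--Miller, \cite{cm}).} Every basis is
uncountable.

\bigskip

Conley and Miller left open whether $E_0$ has any measure successor, and
in particular whether $\ET$ is one. Theorem 1 settles both questions.
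(Greb\'{\i}k and Lutz have proposed in lectures a different route to a
successor, through lossless expanders.) Since a basis must contain each
successor up to $\leq_M$-equivalence, we also find that every basis has
the cardinality of the continuum.

It is shown in \cite{cm} that for relations such as $\ET$, being a
successor amounts to having only one class of ergodic quasi-invariant
measures that are not hyperfinite. So the real content of Theorem 1 is a
measure rigidity statement:

\paragraph{Theorem 2.} Let $\nu$ be any Borel probability measure on
$\T^2$. Then $\ET$ is $\nu$-hyperfinite if and only if
$\nu\perp\lambda$.

\bigskip

Theorem 2 in turn follows from a fact about measures in which no group
appears. Let $d\geq2$, and let $\Gr$ be the compact space of linear
subspaces $V\subseteq\R^d$ with $0<\dim V<d$.

\paragraph{Theorem 3.} To each non-atomic finite Borel measure $\nu$ on
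$\R^d$ which is singular to Lebesgue measure, one can assign a
measurable map $x\mapsto m^\nu_x\in\Prob(\Gr)$, defined $\nu$-a.e., in
such a way that:
\begin{enumerate}[(i)]
\item if $\nu'\ll\nu$, then $m^{\nu'}_x=m^\nu_x$ for $\nu'$-a.e.\ $x$;
\item if $g:U\to U'$ is a $C^1$ diffeomorphism between open subsets of
$\R^d$ and $\nu$ is concentrated on $U$, then
$$
m^{g_*\nu}_{g(x)}=Dg(x)_*\,m^\nu_x\quad\text{for $\nu$-a.e.\ $x$.}
$$
\end{enumerate}

Even for invariant measures, this has a consequence worth stating.

\paragraph{Corollary.} Let a countable group act by $C^1$
diffeomorphisms on a manifold of dimension at least $2$. Suppose that it
preserves no probability measure on the bundle of proper non-zero
tangent subspaces. Then every ergodic invariant probability measure is
finitely supported or absolutely continuous.

\bigskip

For Zariski dense subgroups of $SL_d(\Z)$ acting on $\T^d$, this
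conclusion is due to Bourgain, Furman, Lindenstrauss and Mozes
\cite{bflm} and to Benoist and Quint \cite{bq}. Non-linear results of
the same kind, for smoother maps, are in \cite{brh} and \cite{befr}.
Those papers also classify stationary measures, which we do not. What we
need here is a statement about \emph{all} quasi-invariant measures. For
the measure $\lambda$ itself, the subrelations of $\ET$ were analyzed by
Ozawa \cite{oz} and Ioana \cite{io}; see also \cite{is}. As in their
work, hyperfiniteness will finally come from the amenability of the
action of $SL_2(\Z)$ on the projective line.

\paragraph{Outline and organization.} In section II we magnify $\nu$
around a point $x$ and average over scales. This gives a random measure
on $\R^d$, whose law $P_x$ transforms by the derivative under
diffeomorphisms. The construction is a variant of the scenery
distributions of Furstenberg \cite{fu} and Hochman \cite{ho}.

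Section III contains the main new idea. Smooth $\nu$ by a Gaussian with
covariance $r^2\Sigma$, and regard the entropy of the result as a
function of the shape $\Sigma$. After averaging over $r$, it becomes
\emph{geodesically convex} on the symmetric space $SL_d(\R)/SO(d)$. Its
minimum, or its behaviour at infinity, then singles out directions. If
the function is too degenerate for this, an argument in the spirit of
the Darmois--Skitovich theorem shows that the smoothed magnifications
are Gaussian. The starting point is a known identity for Fisher
information (see \cite{vi}, \cite{pp}), which we reprove.

Section IV treats singular measures whose magnifications look like
Lebesgue measure. For these, directions are supplied by the H-measures
of Tartar \cite{ta} and G\'erard \cite{ge}. In section V we put the
cases together and prove Theorems 3, 2 and 1, in that order.

\heading{Sceneries}

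Fix $d\geq2$. Until further notice, $\nu$ and $\nu'$ denote non-atomic,
compactly supported probability measures on $\R^d$. A $C^1$
diffeomorphism of $\R^d$ is \emph{tame} if it agrees with an affine map
outside a compact set. A tame map is bi-Lipschitz, and its derivative is
uniformly continuous.

Suppose $GL_d(\R)$ acts on a space $Y$, and that to each $\nu$ in some
class of measures we have assigned a measurable map
$x\mapsto y^\nu_x\in Y$. We call the assignment \emph{local} if
$y^{\nu'}_x=y^\nu_x$ holds $\nu'$-a.e.\ whenever $\nu'\ll\nu$. We call
it \emph{natural} if $y^{g_*\nu}_{g(x)}=Dg(x)\,y^\nu_x$ holds
$\nu$-a.e.\ whenever $g$ is tame.

\paragraph{Averaging over scales.} Fix a free ultrafilter $\mathcal U$
on $\N$. For a bounded Borel function $F$ on $(0,\infty)$, put
$$
\Av_r F(r)=\lim_{n\to\mathcal U}\frac1n\int_0^nF(e^{-t})\,dt.
$$
This is a positive linear functional. It equals $\lim_{r\to0}F(r)$ when
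that limit exists, and it is unchanged if $F(r)$ is replaced by $F(cr)$,
$c>0$.

\paragraph{Observation.} Let $Y$ be a Polish metric space, and let
$y_r(x)\in Y$ be Borel in $(r,x)$. Suppose that the laws of the maps
$y_r$ under $\nu$ form a tight family. By Prokhorov's theorem and
disintegration, there is an a.e.\ unique measurable family
$\rho_x\in\Prob(Y)$ such that
$$
\Av_r\int F(x,y_r(x))\,d\nu(x)=\iint F(x,y)\,d\rho_x(y)\,d\nu(x)
$$
for all bounded continuous $F$. We call $(\rho_x)$ the \emph{limit law}
of $(y_r)$. By approximation, the formula still holds when $F$ is
multiplied by a function of $x$ in $L^1(\nu)$. So the limit law does not
change if $\nu$ is replaced by $\nu'\ll\nu$. Testing against Lipschitz
$F$, we see that it also does not change if $y_r$ is replaced by $y'_r$,
where $\operatorname{dist}(y_r,y'_r)\to0$ in measure as $r\to0$. The
same remarks apply to a sequence $(y_n)$, with $\lim_{n\to\mathcal U}$
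in place of $\Av_r$.

\paragraph{The space of sceneries.} Let $\PP\subseteq\Gr$ be the space
of lines, and let
$$
w(z)=(1+|z|)^{-d-2}.
$$
Let $\cM$ be the set of non-zero Borel measures $\eta$ on
$\R^d\times\PP$ with $\int w(z)\,d\eta(z,\ell)<\infty$, taken up to a
positive factor. The map $\eta\mapsto w\eta/\int w\,d\eta$ identifies
$\cM$ with $\Prob(\R^d\times\PP)$. We give $\cM$ the resulting bounded
Lipschitz metric, which induces the weak topology and is dominated by
the total variation distance. The diagonal action of $GL_d(\R)$ on
$\R^d\times\PP$ induces an action on $\cM$. It is continuous, since
$w(Lz)/w(z)$ is bounded above and away from zero, locally uniformly in
$L$.

The \emph{scenery} $\nu_{x,r}\in\cM$ is the image of $\nu$ under
$$
x'\longmapsto\Big(\frac{x'-x}{r},\ \R(x'-x)\Big).
$$
This makes sense because $\nu(\{x\})=0$. The second coordinate will
remember directions even when, in the limit, all the mass collapses to
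the origin. The probability measure representing $\nu_{x,r}$ is the
image of
$$
d\kappa^\nu_{x,r}(x')=
\frac{w((x'-x)/r)\,d\nu(x')}{\int w((x''-x)/r)\,d\nu(x'')}.
$$

\paragraph{Lemma 1.} There is a constant $C$, depending only on $d$,
such that for all Borel $f\geq0$ and all $r>0$,
\begin{equation}\label{kernel}
\iint\Big(1+\frac{|x'-x|}{r}\Big)f(x')\,d\kappa^\nu_{x,r}(x')\,d\nu(x)
\leq C\int f\,d\nu.
\end{equation}
Moreover, if $\nu'\ll\nu$, then
$\int\|\kappa^{\nu'}_{x,r}-\kappa^\nu_{x,r}\|\,d\nu'(x)\to0$ as $r\to0$,
where the norm is total variation.

\begin{proof}
A ball of radius $2^kr$ is covered by $O(2^{kd})$ Borel sets of diameter
less than $r$. The $\nu$-integral of $1/\nu(B(x,r))$ over any one of
them is at most $1$. Hence, for every $x'$,
$$
\int_{B(x',2^kr)}\frac{d\nu(x)}{\nu(B(x,r))}=O(2^{kd}).
$$
The denominator in the definition of $\kappa^\nu_{x,r}$ is at least
$2^{-d-2}\nu(B(x,r))$, and $(1+|z|)w(z)$ is at most a constant times
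$\sum_{k\geq0}2^{-k(d+1)}\mathbf 1_{|z|<2^k}$. Now \eqref{kernel}
follows from Fubini's theorem.

It follows that for every $f\in L^1(\nu)$,
\begin{equation}\label{leb}
\iint|f(x')-f(x)|\,d\kappa^\nu_{x,r}(x')\,d\nu(x)\to0\qquad(r\to0).
\end{equation}
Indeed, for Lipschitz $f$ the integral is $O(r)$ by \eqref{kernel}, and
\eqref{kernel} also allows us to pass to limits in $L^1(\nu)$.

Let $\nu'=f\nu$, and write $\kappa=\kappa^\nu_{x,r}$ and
$\kappa'=\kappa^{\nu'}_{x,r}$. Then $f\kappa=\kappa(f)\kappa'$, so
$$
f(x)\|\kappa'-\kappa\|\leq|f(x)-\kappa(f)|+\|f\kappa-f(x)\kappa\|
\leq2\int|f(x')-f(x)|\,d\kappa(x').
$$
Integrate against $\nu$ and use \eqref{leb}.
\end{proof}

The probability measures on $\R^d\times\PP$ under which $|z|$ has mean
at most $R$ form a compact set. So \eqref{kernel}, with $f=1$, shows
that the laws of the maps $x\mapsto\nu_{x,r}$ are tight. We denote their
limit law by
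$$
P^\nu_x\in\Prob(\cM).
$$

\paragraph{Proposition 1.} The assignment $P^\nu_x$ is local and
natural. For $\nu$-a.e.\ $x$, the measure $P^\nu_x$ is invariant under
the scalar matrices $cI$, $c>0$.

\begin{proof}
Locality follows from Lemma 1 and the Observation. Since
$(cI)\nu_{x,r}=\nu_{x,r/c}$, almost every $P^\nu_x$ is invariant under
$cI$ for all rational $c>0$, and hence for all $c>0$.

Let $g$ be tame, and put $g_{x,r}(z)=(g(x+rz)-g(x))/r$. Then
$(g_*\nu)_{g(x),r}$ is the image of $\nu_{x,r}$ under the map
$$
(z,\R z)\longmapsto(g_{x,r}(z),\R g_{x,r}(z)).
$$
The weight $w(g_{x,r}(z))/w(z)$ lies between two positive constants
depending only on $g$. For each $R$ we have
$|g_{x,r}(z)-Dg(x)z|/|z|\to0$ as $r\to0$, uniformly in $x$ and in
$0<|z|\leq R$. So on this range both the map and the weight are
uniformly close to those defined by $Dg(x)$. By \eqref{kernel}, the
range $|z|>R$ has normalized weighted mass at most $C/R$ on average over
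$x$. Therefore
$$
\operatorname{dist}\big((g_*\nu)_{g(x),r},\,Dg(x)\nu_{x,r}\big)\to0
$$
in $\nu$-measure. Since $(x,\eta)\mapsto(g(x),Dg(x)\eta)$ is continuous,
naturality follows from the Observation.
\end{proof}

\heading{The Convexity Lemma}

For a positive definite matrix $\Sigma$, let $p_\Sigma$ be the centred
Gaussian density with covariance $\Sigma$. For $\eta\in\cM$ define
$$
u_{\eta,\Sigma}(y)=\int p_\Sigma(y-z)\,d\eta(z,\ell),\qquad
K_{\eta,\Sigma}(y)=-\Hess\log u_{\eta,\Sigma}(y).
$$
We use the same notation for measures on $\R^d$. The function
$u_{\eta,\Sigma}$ is smooth and positive. It grows at most polynomially,
because $p_\Sigma(y-z)\leq C_\Sigma\,w(z)/w(y)$. The symmetric matrix
$K_{\eta,\Sigma}(y)$ does not depend on the normalization of $\eta$, and
it is jointly continuous in $(\eta,\Sigma,y)$. For $L\in GL_d(\R)$ we
have
\begin{equation}\label{covar}
K_{L\eta,L\Sigma L^T}(Ly)=(L^T)^{-1}K_{\eta,\Sigma}(y)L^{-1}.
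\end{equation}

Given $P\in\Prob(\cM)$, let $\eta$ have law $P$, let $N$ be an
independent standard Gaussian vector, and put
$$
K_\Sigma=K_{\eta,\Sigma}(\Sigma^{1/2}N),\qquad
J_P(\Sigma)=\EE_P K_\Sigma .
$$

\paragraph{Definition.} $P$ is \emph{admissible} if it is invariant
under positive scalar matrices, $\EE_P\|K_\Sigma\|^4$ is locally bounded
in $\Sigma$, and $J_P$ is a $C^1$ function whose derivative in the
direction of any symmetric matrix $A$ is
\begin{equation}\label{deriv}
\partial_AJ_P(\Sigma)=-\EE_P[K_\Sigma AK_\Sigma].
\end{equation}

By \eqref{covar}, if $P$ is admissible then so is $LP$, and
\begin{equation}\label{Jcovar}
J_{LP}(L\Sigma L^T)=(L^T)^{-1}J_P(\Sigma)L^{-1}.
\end{equation}

\paragraph{Proposition 2.} $P^\nu_x$ is admissible for $\nu$-a.e.\ $x$.

\begin{proof}
We first compute with $\nu$ itself. Write $u=u_{\nu,\Sigma}$,
$K=K_{\nu,\Sigma}$ and
$\mathcal L=\frac12\sum_{a,b}A_{ab}\partial_a\partial_b$. The heat
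equation $\partial_Au=\mathcal Lu$ gives
$$
\partial_A\log u=\mathcal L\log u
+\tfrac12\langle A\nabla\log u,\nabla\log u\rangle .
$$
Differentiating twice in $y$,
$$
\partial_AK_{ij}=\mathcal LK_{ij}
+\langle A\nabla\log u,\nabla K_{ij}\rangle-(KAK)_{ij}.
$$
Since $\nu$ has compact support, $u$ has Gaussian decay and all
derivatives of $\log u$ grow at most polynomially. So we may
differentiate under the integral sign and integrate by parts. We have
$\int(\mathcal Lu)K_{ij}=\int u\,\mathcal LK_{ij}$ and
$\int\langle A\nabla u,\nabla K_{ij}\rangle=-2\int u\,\mathcal LK_{ij}$.
Three terms therefore cancel, and
\begin{equation}\label{fisher}
\partial_A\int K\,u\,dy=-\int KAK\,u\,dy .
\end{equation}

Let $X$ have law $\nu$, and let $Q_r$ be the law of $\nu_{X,r}$. Since
$K_{\nu_{x,r},\Sigma}(y)=r^2K_{\nu,r^2\Sigma}(x+ry)$, we have
\begin{equation}\label{scaled}
J_{Q_r}(\Sigma)=r^2\int K_{\nu,r^2\Sigma}\,u_{\nu,r^2\Sigma}\,dy ,
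\end{equation}
and \eqref{fisher} says that $Q_r$ satisfies \eqref{deriv}. In
integrated form, with $A=\Sigma_1-\Sigma_0$ and $\Sigma_s=\Sigma_0+sA$,
this reads
\begin{equation}\label{integrated}
\EE\Big[K_{\Sigma_1}-K_{\Sigma_0}
+\int_0^1K_{\Sigma_s}AK_{\Sigma_s}\,ds\Big]=0 .
\end{equation}

Next, let $Y=\Sigma^{1/2}N$ be independent of $X$. Direct
differentiation and Bayes' formula give
$$
K_{\nu_{X,r},\Sigma}(Y)
=\Sigma^{-1}-\Sigma^{-1}\Cov(Y\mid X+rY)\,\Sigma^{-1}.
$$
The conditional covariance has norm at most $\EE(|Y|^2\mid X+rY)$. By
Jensen's inequality, $Q_r$ thus satisfies
\begin{equation}\label{moment}
\EE\|K_\Sigma\|^4\leq c(\Sigma),
\end{equation}
where $c$ is a continuous function independent of $\nu$ and $r$.

By truncation, \eqref{moment} passes from the measures $Q_r$ to their
average limit $\int P^\nu_x\,d\nu(x)$. It also makes all terms in
\eqref{integrated} uniformly integrable, so \eqref{integrated} passes to
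the limit as well, and
\begin{equation}\label{Jlimit}
\Av_rJ_{Q_r}(\Sigma)=\int J_{P^\nu_x}(\Sigma)\,d\nu(x).
\end{equation}
Apply this to the normalized restrictions of $\nu$ to all Borel sets of
positive measure. By locality, for a.e.\ $x$ the measure $P^\nu_x$
satisfies \eqref{integrated} and \eqref{moment} for all matrices with
rational entries. By Fatou's lemma it satisfies \eqref{moment} for all
$\Sigma$. Hence $\EE K_\Sigma$ and $\EE[K_\Sigma AK_\Sigma]$ are
continuous in $\Sigma$, so \eqref{integrated} holds for all
$\Sigma_0,\Sigma_1$. This gives \eqref{deriv}. Invariance under scalars
is part of Proposition 1.
\end{proof}

Let $P$ be admissible. The expression $\tr(BK_\Sigma AK_\Sigma)$ is
symmetric in $A$ and $B$. So by \eqref{deriv} there is a unique $C^2$
function $\varphi_P$ on the cone of positive definite matrices with
$$
\varphi_P(I)=0,\qquad\partial_A\varphi_P(\Sigma)=\tr(AJ_P(\Sigma)).
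$$
Up to normalization, this is the averaged entropy described in the
introduction.

Let $\cS$ be the symmetric space of positive definite matrices of
determinant $1$. It is complete, simply connected and non-positively
curved. The geodesics through $I$ are the curves $s\mapsto e^{sS}$, with
$S$ symmetric of trace zero. The group $GL_d(\R)$ acts transitively by
the isometries $L\cdot\Sigma=|\det L|^{-2/d}L\Sigma L^T$. By
\eqref{Jcovar} and the scalar invariance of $P$,
\begin{equation}\label{phicovar}
\varphi_{LP}(L\cdot\Sigma)-\varphi_P(\Sigma)
\quad\text{is independent of }\Sigma\in\cS .
\end{equation}

\paragraph{The Convexity Lemma.} If $P$ is admissible, then $\varphi_P$
is convex along every geodesic of $\cS$. More precisely,
\begin{equation}\label{hessian}
\frac{d^2}{ds^2}\Big|_{s=0}\varphi_P(e^{sS})
=\frac12\,\EE_P\|SK_I-K_IS\|_{HS}^2 .
\end{equation}

\begin{proof}
Write $K=K_I$. Scalar invariance and \eqref{Jcovar} give
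$J_P(cI)=c^{-1}J_P(I)$. Differentiating at $c=1$ and using
\eqref{deriv}, we get
$$
J_P(I)=\EE_PK^2 .
$$
By the chain rule, the left side of \eqref{hessian} is therefore
$$
\tr(S^2J_P(I))-\EE_P\tr(SKSK)=\EE_P\big[\tr(S^2K^2)-\tr(SKSK)\big],
$$
which equals the right side. By \eqref{phicovar}, the second derivative
along a geodesic at any other point is of the same form, with $P$
replaced by some $LP$. So it is non-negative.
\end{proof}

We now examine the case of equality. Let $M(P)\subseteq\cS$ be the set
where $\varphi_P|\cS$ attains its minimum. It is closed and convex, and
may be empty. If it is not empty, let $\cA(P)$ be the real matrix
algebra generated by
$$
\{\Sigma'\Sigma^{-1}:\Sigma,\Sigma'\in M(P)\}.
$$
For $\eta\in\cM$, let $V(\eta)$ be the largest linear subspace whose
translations preserve the $\R^d$-marginal of $\eta$. Convolution with a
Gaussian is injective on tempered measures, so
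$$
V(\eta)=\{v:\partial_vu_{\eta,I}\equiv0\}.
$$
All three objects are equivariant:
$$
M(LP)=L\cdot M(P),\qquad\cA(LP)=L\cA(P)L^{-1},\qquad V(L\eta)=LV(\eta).
$$

\paragraph{Lemma 2.} Let $P$ be admissible, and suppose $M(P)$ has more
than one point. Then $\cA(P)$ is semisimple. If it is simple, then for
$P$-a.e.\ $\eta$, either $\eta$ is a finite measure or $V(\eta)\neq0$.

\begin{proof}
We may assume that $I\in M=M(P)$. Then $\cA=\cA(P)$ is generated by the
symmetric matrices in $M$. It is closed under transposition, and so it
is semisimple.

Suppose $\cA$ is simple. Commuting symmetric matrices which are not all
scalar generate, with $I$, an algebra $\R^k$ with $k\geq2$. Hence there
are $A,B\in M$ with $AB\neq BA$.

If $e^S\in M$, then $\varphi_P(e^{sS})$ is constant for $0\leq s\leq1$.
By \eqref{hessian}, $K_I$ almost surely commutes with $S$. Now $\cA$ is
generated by finitely many elements of $M$, and $K_{\eta,I}(y)$ is
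continuous in $y$. So for $P$-a.e.\ $\eta$, the Hessian of
$\log u_{\eta,I}$ commutes with $\cA$ at every point. Fix such an
$\eta$, and write $u=u_{\eta,I}$.

Let $T$ be the third derivative of $\log u$ at some point, viewed as a
symmetric trilinear form. Differentiating the commutation relation shows
that a matrix in $M$ can be moved from any argument of $T$ to any other.
Thus
$$
T(ABv,v',v'')=T(v,Av',Bv'')=T(BAv,v',v'').
$$
The subspace $W=\{v:T(v,\cdot,\cdot)=0\}$ is invariant under $M$, hence
under $\cA$, and it contains the range of $AB-BA$. The elements of $\cA$
with range in $W$ therefore form a non-zero two-sided ideal. This ideal
contains $I$, so $T=0$.

We have shown that
$\log u(y)=-\frac12\langle Ky,y\rangle+\langle b,y\rangle+c$ for
constants $K,b,c$. Since $u$ grows at most polynomially, $K$ is positive
semidefinite and $b\perp\ker K$. So $\ker K\subseteq V(\eta)$. If
$\ker K=0$, then $u$ is integrable, and $\eta$ is finite.
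\end{proof}

\heading{Flat measures}

Call $P\in\Prob(\cM)$ \emph{flat} if $V(\eta)=\R^d$ for $P$-a.e.\
$\eta$, and call $\nu$ \emph{flat} if $P^\nu_x$ is flat for
$\nu$-a.e.\ $x$. By Proposition 1, if $\nu$ is flat then so is every
$\nu'\ll\nu$, and so is $g_*\nu$ for every tame $g$. The sceneries of a
flat measure do not distinguish it from Lebesgue measure, so here we
must use singularity in another way.

\paragraph{Proposition 3.} There is a local and natural assignment
$m^\nu_x\in\Prob(\Gr)$ on the class of flat singular measures $\nu$.

\bigskip

We need two lemmas. Write $q_r=p_{r^2I}$ and $u^\nu_r=\nu*q_r$. For a
probability density $u$, let $g_*u$ denote the density of its image
under $g$.

\paragraph{Lemma 3.} If $\nu$ is flat and $g$ is tame, then
$$
\Av_r\|u^{g_*\nu}_r-g_*u^\nu_r\|_1=0 .
$$

\begin{proof}
If $P$ is flat then $J_P=0$. Take traces in \eqref{scaled} and
\eqref{Jlimit} at $\Sigma=I$, and integrate by parts. This gives
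$\Av_r\,r^2\int|\nabla u^\nu_r|^2/u^\nu_r=0$. By the Cauchy--Schwarz
inequality,
\begin{equation}\label{gradient}
\Av_r\,r\|\nabla u^\nu_r\|_1=0 .
\end{equation}
The same holds for $g_*\nu$.

Let $a_r=u^{g_*\nu}_r$ and $b_r=g_*u^\nu_r$, and fix $R>0$. In what
follows $C$ depends only on $g$. If $X$ has law $\nu$, then $a_r$ and
$b_r$ are the densities of $g(X)+rN$ and $g(X+rN)$. These two random
points are at mean distance at most $Cr$. Since
$\|q_s(\cdot-v)-q_s\|_1\leq|v|/s$, we get
$$
\|(a_r-b_r)*q_{Rr}\|_1\leq C/R .
$$
On the other hand,
$$
\|a_r-a_r*q_{Rr}\|_1\leq CRr\|\nabla a_r\|_1 .
$$
We have $b_r=j\cdot(u^\nu_r\circ g^{-1})$, where $j=|\det Dg^{-1}|$ is
bounded and uniformly continuous. So, likewise,
$$
\|b_r-b_r*q_{Rr}\|_1\leq CRr\|\nabla u^\nu_r\|_1+o(1)\qquad(r\to0).
$$
By \eqref{gradient}, $\Av_r\|a_r-b_r\|_1\leq C/R$. Now let $R\to\infty$.
\end{proof}

Let $\HH\subseteq\Gr$ be the space of hyperplanes, and let $\dot\R^d$ be
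the one-point compactification of $\R^d$. A function $b\in C(\dot\R^d)$
acts on $L^2(\R^d)$ by multiplication. A function $a\in C(\HH)$ acts as
the Fourier multiplier $\xi\mapsto a(\xi^\perp)$. The commutator of two
such operators is compact; this is Tartar's first commutation lemma
\cite{ta}. So the two actions combine to a unital $*$-homomorphism
$$
\Op:C(\dot\R^d\times\HH)\to\mathcal B(L^2)/\mathcal K(L^2)
$$
into the Calkin algebra.

For tame $g$, define a unitary operator by
$Uf=|\det Dg|^{1/2}f\circ g$, and let
$$
\hat g(x,H)=(g(x),Dg(x)H).
$$
Since $Dg$ is constant near infinity, $\hat g$ extends to a
homeomorphism of $\dot\R^d\times\HH$. For smooth $g$ the next lemma is
the usual invariance of the principal symbol. We give a proof which
needs only one derivative.

\paragraph{Lemma 4.} $U\Op(F)U^*=\Op(F\circ\hat g)$ for all
$F\in C(\dot\R^d\times\HH)$.

\begin{proof}
This is clear if $F$ depends only on $x$. Let $\pi(H)$ be the orthogonal
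projection matrix onto the line $H^\perp$. By the Stone--Weierstrass
theorem, it remains to treat the entries of $\pi$.

Let $G\subseteq L^2(\R^d,\C^d)$ be the closure of
$\{\nabla f:f\in C^1_c\}$. The orthogonal projection $\Pi$ onto $G$ is
the Fourier multiplier $\pi(\xi^\perp)$. Let $U$ act on vector fields
componentwise. By the chain rule, $UG=BG$, where $B$ is multiplication
by the matrix function $|\det Dg|^{1/2}(Dg^T)^{-1}$. So $U\Pi U^*$ is
the orthogonal projection onto $BG$, that is,
$$
U\Pi U^*=B\Pi\,(\Pi B^*B\Pi+1-\Pi)^{-1}\,\Pi B^* .
$$
Since $\Op$ is a $*$-homomorphism, the class of this operator is $\Op$
of the matrix function given by the same formula in $B(x)$ and $\pi(H)$.
That function is the orthogonal projection onto
$B(x)H^\perp=(Dg(x)H)^\perp$, as required.
\end{proof}

\begin{proof}[Proof of Proposition 3.]
Let $\psi^\nu_r=\sqrt{u^\nu_r}$, a unit vector in $L^2(\R^d)$. We claim
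that $\psi^\nu_r\to0$ weakly as $r\to0$. Given $\varepsilon>0$,
singularity provides open sets $O$ of arbitrarily small Lebesgue measure
with $\nu(O)>1-\varepsilon$. For such an $O$ and all small $r$ we have
$\int_Ou^\nu_r>1-\varepsilon$, and so
$$
|\langle\psi^\nu_r,h\rangle|\leq
\|h\mathbf 1_O\|_2+\sqrt\varepsilon\,\|h\|_2\qquad(h\in L^2).
$$
This proves the claim.

Consequently the state
$T\mapsto\Av_r\langle T\psi^\nu_r,\psi^\nu_r\rangle$ vanishes on compact
operators. Composing it with $\Op$ gives a probability measure $m^\nu$
on $\dot\R^d\times\HH$, whose first marginal is $\nu$. Let $(m^\nu_x)$
be its disintegration.

To prove locality, let $\nu'=f\nu$, and let $h\geq0$ be continuous with
compact support. Using $(\sqrt a-\sqrt b)^2\leq|a-b|$ and the uniform
continuity of $h^2$, we get
$$
\|\psi^{\nu'}_r-h\psi^\nu_r\|_2^2\leq\|u^{\nu'}_r-h^2u^\nu_r\|_1
\leq\|f-h^2\|_{L^1(\nu)}+o(1).
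$$
The vectors $h\psi^\nu_r$ give rise in the same way to the measure
$h^2m^\nu$. Letting $h^2\to f$ in $L^1(\nu)$, we obtain
$m^{\nu'}=fm^\nu$, which is locality.

If $g$ is tame, then $\sqrt{g_*u^\nu_r}=U^*\psi^\nu_r$. By Lemma 3,
$\Av_r\|\psi^{g_*\nu}_r-U^*\psi^\nu_r\|_2=0$. Lemma 4 now gives
$m^{g_*\nu}=\hat g_*m^\nu$, which is naturality.
\end{proof}

\heading{The main argument}

\begin{proof}[Proof of Theorem 3.]
It suffices to find a local and natural assignment for non-atomic
singular probability measures with compact support. Indeed, by locality
we can then define $m^\nu$ in general by restricting $\nu$ to balls, and
(i) holds. For (ii), let $x_0\in U$, let $g_0$ be the affine
approximation of $g$ at $x_0$, and let $\chi$ be a smooth compactly
supported function equal to $1$ near $0$. For small $\varepsilon$ the
map
$$
x\longmapsto g_0(x)+\chi\big((x-x_0)/\varepsilon\big)\big(g(x)-g_0(x)\big)
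$$
has derivative uniformly close to $Dg(x_0)$. So it is a tame
diffeomorphism, and it agrees with $g$ near $x_0$. Countably many such
neighbourhoods cover $U$, and (ii) follows.

We divide the admissible measures $P$ into six types, assigning to each
$P$ the first type that applies. In four cases we define at once a
measure $m(P)\in\Prob(\Gr)$.

\begin{enumerate}[(1)]
\item \emph{With positive probability, $\eta$ is finite.} Let $m(P)$ be
the expectation, conditional on this event, of the $\PP$-marginal of
$\eta$ normalized to have mass one.

\item \emph{With positive probability, $V(\eta)\in\Gr$.} Let $m(P)$ be
the law of $V(\eta)$, conditional on this event.

\item \emph{$P$ is flat.}

\item \emph{$M(P)$ is a single point $\Sigma$.} Let $m(P)$ be the law of
the line spanned by a centred Gaussian vector with covariance $\Sigma$.

\item \emph{$M(P)$ has more than one point.} Since (1)--(3) fail, with
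positive probability $\eta$ is infinite and $V(\eta)=0$. By Lemma 2,
$\cA(P)$ is semisimple but not simple. So the ranges of its minimal
central idempotents belong to $\Gr$. Let $m(P)$ be the uniform measure
on this finite set.

\item \emph{$M(P)$ is empty.}
\end{enumerate}

Each type is $GL_d(\R)$-invariant, and $m(LP)=L_*m(P)$ in cases (1),
(2), (4) and (5). When $P=P^\nu_x$, all these objects are measurable in
$x$. In fact $\varphi_P$ and its derivatives are measurable in $x$ and
continuous in $\Sigma$. So $M(P)$, where non-empty, has a dense sequence
of measurable selections, and the rest is linear algebra.

By Propositions 1 and 2 we may split $\nu$ according to the type of
$P^\nu_x$, and treat separately the measures for which this type is
a.e.\ constant. For types (1), (2), (4) and (5) we put
$m^\nu_x=m(P^\nu_x)$, which is local and natural by Proposition 1. For
type (3) we use Proposition 3.

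There remains type (6). Write $\varphi_x=\varphi_{P^\nu_x}|\cS$, and
consider its downward gradient flow on $\cS$. By the Convexity Lemma and
the first variation formula, the distance between two trajectories is
non-increasing. In particular each trajectory has non-increasing speed,
and so exists for all positive times. Each trajectory eventually leaves
every compact set. Otherwise it would have an accumulation point,
$\varphi_x$ would be bounded below along it, and its speed would tend to
zero. The accumulation point would then be critical, hence a minimum.

Let $\Sigma^\nu_n(x)$ be the position at time $n$ of the trajectory
starting at $I$. Write $[\Sigma]=\Sigma/\tr\Sigma$. This lies in the
compact space of positive semidefinite matrices of trace $1$. Let
$(\rho^\nu_x)$ be the limit law of the sequence $[\Sigma^\nu_n(x)]$.
Since $\det[\Sigma^\nu_n(x)]\to0$, the measure $\rho^\nu_x$ is
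concentrated on non-zero singular matrices. Let $m^\nu_x$ be its image
under the map sending a matrix to its range. This is local, by
Proposition 1 and the Observation.

Let $g$ be tame, and put
$\Sigma'_n(x)=Dg(x)^{-1}\cdot\Sigma^{g_*\nu}_n(g(x))$. By Proposition 1
and \eqref{phicovar}, this is the position at time $n$ of the trajectory
of $\varphi_x$ starting at $Dg(x)^{-1}\cdot I$. Its distance from
$\Sigma^\nu_n(x)$ is thus bounded independently of $n$ and $x$. So for
some $c\geq1$,
$$
c^{-1}[\Sigma^\nu_n(x)]\leq[\Sigma'_n(x)]\leq c\,[\Sigma^\nu_n(x)]
$$
as quadratic forms. These inequalities define a closed set of pairs, so
they hold almost surely under the limit law of the pair. Two positive
semidefinite matrices satisfying them have the same range. Under the
limit law, the range of the first has distribution $m^\nu_x$, and the
range of the second has distribution
$(Dg(x)^{-1})_*m^{g_*\nu}_{g(x)}$. This proves naturality.
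\end{proof}

By (i) and (ii), the fields obtained in different charts of a manifold
agree almost everywhere. So Theorem 3 can be phrased for group actions.

\paragraph{Theorem 3$'$.} Let a countable group $\Gamma$ act by $C^1$
diffeomorphisms on a manifold $X$ of dimension at least $2$. Let $\nu$
be a quasi-invariant probability measure which is non-atomic and
singular. Then there is a measurable family of probability measures
$m_x$ on the proper non-zero subspaces of $T_xX$ such that
$$
m_{\gamma x}=D\gamma(x)_*m_x\quad
\text{for all $\gamma\in\Gamma$ and $\nu$-a.e.\ $x$.}
$$

\begin{proof}[Proof of the Corollary.]
An ergodic invariant probability measure $\nu$ which is neither finitely
supported nor absolutely continuous is non-atomic and singular. Then
$\int m_x\,d\nu(x)$ is an invariant probability measure on the bundle of
subspaces, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem 2.]
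Let $\Gamma=SL_2(\Z)$. If $\nu$ is not singular, then every $\nu$-conull
Borel set has positive Lebesgue measure. If $\ET$ were hyperfinite on
such a set, it would be hyperfinite on its saturation, which is
$\lambda$-conull. This is impossible, since $\Gamma$ is non-amenable,
preserves $\lambda$, and acts freely $\lambda$-a.e.

Now let $\nu\perp\lambda$. Enumerate $\Gamma$ as $(\gamma_k)_{k\geq1}$.
Replacing $\nu$ by $\sum_k2^{-k}(\gamma_k)_*\nu$, we may assume that
$\nu$ is quasi-invariant. Its atoms form a countable invariant set, on
which $\ET$ is hyperfinite, so we may also assume that $\nu$ is
non-atomic. Theorem 3$'$ then gives a measurable map
$x\mapsto m_x\in\Prob(\PP)$, where $\PP$ is the real projective line,
with $m_{\gamma x}=\gamma_*m_x$ a.e.

The group $\Gamma$ is discrete in $SL_2(\R)$, and $\PP$ is the quotient
of $SL_2(\R)$ by a closed amenable subgroup. So the action of $\Gamma$
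on $\PP$ is topologically amenable \cite[Theorem 5.4.1]{bo}. This means
that there are continuous maps $b_n:\PP\to\Prob(\Gamma)$ with
$$
\sup_{\ell\in\PP}\|b_n(\gamma\ell)-\gamma b_n(\ell)\|_1\to0
\qquad(\gamma\in\Gamma).
$$
Let $\beta^n_x$ be the image of $\int b_n(\ell)\,dm_x(\ell)$ under
$\delta\mapsto\delta^{-1}x$. It is a probability measure on the orbit of
$x$, and $\|\beta^n_{\gamma x}-\beta^n_x\|_1\to0$ for all $\gamma$ and
a.e.\ $x$. Thus $\ET$ is $\nu$-amenable. By the theorem of Connes,
Feldman and Weiss \cite{cfw}, it is $\nu$-hyperfinite.
\end{proof}

The step from Theorem 2 to Theorem 1 is the easy direction of the
criterion of Conley and Miller \cite{cm}. We include the proof.

\paragraph{Lemma 5.} Let $E$ be a countable Borel equivalence relation
on $X$ with an ergodic invariant probability measure $\mu$. Suppose that
$E$ is not $\mu$-hyperfinite, but is $\nu$-hyperfinite for all
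$\nu\perp\mu$. Then $E$ is a measure successor of $E_0$.

\begin{proof}
The Glimm--Effros dichotomy gives $E_0\leq_BE$, and so $E_0<_ME$. Let
$F\leq_ME$ be a countable Borel equivalence relation which is not
measure hyperfinite. We must show that $E\leq_MF$.

Choose $\rho$ such that $F$ is not $\rho$-hyperfinite, and a Borel
reduction $\pi$ of $F|C$ to $E$, where $C$ is $\rho$-conull. Since $\pi$
is countable-to-one, the Lusin--Novikov theorem shows that the
saturation $Z$ of $\pi(C)$ is Borel and that $E|Z\leq_BF$. If
$\mu(Z)=0$, then $E$ is $\pi_*\rho$-hyperfinite, and so $F$ is
$\rho$-hyperfinite. Hence $\mu(Z)=1$. It remains to prove that
$E\leq_ME|Z$.

The product of $E_0$ with equality on $2^\N$ is hyperfinite, so it
reduces to $E_0$, and thus to $E|Z$. This gives pairwise disjoint
invariant Borel sets $Z_t\subseteq Z$, $t\in2^\N$, with
$E_0\leq_BE|Z_t$. Given a probability measure $\nu$ on $X$, pick $t$
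with $\nu(Z_t)=0$. The restriction of $\nu$ to $X\setminus Z$ is
singular to $\mu$. So after removing a $\nu$-null set,
$E|(X\setminus Z)$ is hyperfinite, and it reduces to $E|Z_t$. Combining
this reduction with the identity on $Z\setminus Z_t$, we reduce $E$ to
$E|Z$ on a $\nu$-conull set.
\end{proof}

To produce many successors we use the following result. Two ergodic
measure preserving relations are \emph{stably orbit equivalent} if their
restrictions to some sets of positive measure are isomorphic by a map
preserving the measure class.

\paragraph{Theorem (Gaboriau--Popa, \cite{gp}; see also {\cite[\S2.1]{ga}}).}
For each $3\leq n<\infty$ there are continuum many a.e.\ free, ergodic,
$\lambda$-preserving actions of $\F_n$ on $\T^2$ whose orbit equivalence
relations are contained in $\ET$ and are pairwise not stably orbit
equivalent.

\begin{proof}[Proof of Theorem 1.]
Hyperfiniteness passes to Borel subequivalence relations. So by Theorem
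2, Lemma 5 applies to every $\lambda$-ergodic Borel subequivalence
relation of $\ET$ which is not $\lambda$-hyperfinite, and also to its
restriction to any invariant conull Borel set. A non-amenable subgroup
of $SL_2(\Z)$ induces such a relation. Indeed, it acts freely a.e., and
it acts ergodically because non-zero vectors of $\Z^2$ have amenable
stabilizers and hence infinite orbits.

Let $3\leq n<\infty$, and restrict each of the Gaboriau--Popa actions to
an invariant conull Borel set on which it is free. The resulting
relations are measure successors of $E_0$. Suppose that two of them
satisfy $F\leq_MF'$. Then there is a Borel set $A$ with $\lambda(A)>0$
and an injective Borel reduction $\pi$ of $F|A$ to $F'$. By ergodicity,
$F$ is not hyperfinite on any set of positive measure. So Theorem 2
shows that $\pi_*(\lambda|A)$ is not singular. After shrinking $A$, this
measure is equivalent to $\lambda|\pi(A)$. Then $\pi$ is a stable orbit
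equivalence, and $F=F'$.

Finally, $\F_3$ is a subgroup of index two in $\F_2$. Inducing a free
ergodic measure preserving action of $\F_3$ on $X$ gives such an action
of $\F_2$ on $X\times\{0,1\}$, as in \cite[section V]{to}. The two orbit
equivalence relations are Borel reducible to each other. So the case
$n=2$ follows from the case $n=3$.
\end{proof}

\paragraph{Remark.} Our results concern measure reducibility, and they
do not decide whether $\ET$ is a successor of $E_0$ under $\leq_B$. What
the proof of Lemma 5 gives in that direction is the following: a
countable Borel equivalence relation $F\leq_B\ET$ is either measure
hyperfinite, or is Borel bireducible with the restriction of $\ET$ to an
invariant Borel set of full Lebesgue measure.

\end{document}
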